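\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Thm}[Th]{Theorem}
\newtheorem{Fact}[Th]{Fact}
\newtheorem{Lem}[Th]{Lemma}

\begin{document}
\title{Coarse dimension and spectral gap in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be a global field of characteristic $p>0$, $K$ a completion of $k$, and $\G$ an absolutely almost simple $k$-group whose adjoint representation is absolutely irreducible.
We show that every finitely generated subgroup of $\G(k)$ with compact open closure in $\G(K)$ has a spectral gap.
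It follows that if $p\nmid n$ then a finitely generated Zariski dense subgroup of $\SL_n(\F_p[t])$ with trace field $\F_p(t)$ yields expanders modulo the powers of any irreducible polynomial.
\end{abstract}

\section{Introduction}
\noindent
Let $\Gamma$ be a dense subgroup of a compact group $G$, generated by a finite symmetric set $S$ containing $1$.
Let $\mu$ be the uniform probability measure on $S$, and given a unitary representation $\rho$ of $G$ put $\rho(\mu)=\sum_g\mu(g)\rho(g)$.
We say that $\Gamma$ has a \textbf{spectral gap} in $G$ if
$$ \sup_\rho \|\rho(\mu)\|<1, $$
where $\rho$ ranges over the nontrivial irreducible unitary representations of $G$.
This does not depend on $S$.
When $G$ is profinite it says that the Cayley graphs of the finite continuous quotients of $G$ form a family of expanders.

\medskip\noindent
Throughout, $k$ is a global field of characteristic $p>0$ and $K$ is its completion at a place $v$.
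We let $\G$ be a connected absolutely almost simple linear algebraic group over $k$, $\g$ its Lie algebra, and $\Ad$ the adjoint representation on $\g$.
Here is the main result.

\begin{Thm}\label{thm:main}
Suppose that $\Ad$ is absolutely irreducible.
Let $\Gamma$ be a finitely generated subgroup of $\G(k)$ whose closure $G$ in $\G(K)$ is compact and open.
Then $\Gamma$ has a spectral gap in $G$.
\end{Thm}

\noindent
The assumption on $\Ad$ holds whenever $p$ is a very good prime for $\G$, for example when $\G=\SL_n$ and $p\nmid n$.
The \textbf{trace field} of $\Gamma$ is the field generated by the traces of the elements of $\Ad\Gamma$.

\begin{Thm}\label{thm:sl}
Let $\F$ be a finite field of characteristic $p$ and let $n\geq 2$ be prime to $p$.
Suppose that a finite symmetric $S\subseteq\SL_n(\F[t])$ generates a Zariski dense subgroup $\Gamma$ with trace field $\F(t)$.
Let $P\in\F[t]$ be irreducible.
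Then the Cayley graphs, with respect to $S$, of the images of $\Gamma$ in $\SL_n(\F[t]/P^N)$, $N\geq1$, form a family of expanders.
In particular they have diameter $O(N)$.
\end{Thm}

\noindent
In characteristic zero such results are due to Bourgain and Gamburd \cite{BG-pn} for $\SL_n(\mathbb{Z}_p)$, to Salehi Golsefidy \cite{SG} for semisimple $p$-adic groups, and to Bourgain and Gamburd \cite{BG-SU} and Benoist and de Saxc\'e \cite{BdS} for compact simple Lie groups.
Bourgain and Varj\'u \cite{BV} and He and de Saxc\'e \cite{HdS} treat arbitrary moduli.
The extension of this theory to function fields is the super-approximation problem in positive characteristic, see \cite{Lub,LSG}.

\medskip\noindent
The closest earlier results are those of Bradford \cite{Bradford} for $\SL_2$ and of Longo and Salehi Golsefidy \cite{LSG} for simple groups.
They obtain expanders modulo square-free polynomials, under restrictions on the degrees of the irreducible factors.
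Modulo the powers of one polynomial the best general results we know for non-arithmetic $\Gamma$ are diameter bounds polynomial in $N$, due to Dinai \cite{Dinai} and Bradford \cite{Bradford2}.
Theorem~\ref{thm:main} solves the problem at a single place when $\Ad$ is absolutely irreducible.
We do not treat arbitrary moduli, and we do not show that the gap is uniform in $v$.

\medskip\noindent
The proofs in characteristic zero rest on sum-product estimates in the local field.
One difficulty in characteristic $p$ is that $K$ has uncountably many closed subfields of finite index, each of which obstructs such estimates.
We avoid them by working in $k$.
Let $\Omega$ be a finite set generating the field $k$.
Let $V_\ell$ be the $\F_p$-span of the products of at most $\ell$ elements of $\Omega$.
Then $\log|V_\ell|$ grows linearly, so $\ell^{-1}\log|X|$ is a \textbf{coarse dimension} for subsets $X$ of $V_\ell$.
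We let $\langle X\rangle_C$ be the set of sums of at most $C$ terms, each of which is plus or minus a product of at most $C$ elements of $X$.
The empty product is allowed.

\begin{Thm}\label{thm:field}
For every $\alpha>0$ and $L\in\N$ there are $D=D(\alpha)$ and $C=C(\alpha,L)$ such that the following holds for all sufficiently large $\ell$.
Suppose $X\subseteq V_\ell$ and $|X|\geq e^{\alpha\ell}$.
Then the field $k_0=\F_p(X)$ has index at most $D$ in $k$, and every element of $k_0$ which is a quotient of two elements of $V_{L\ell}$ is a quotient of two elements of $\langle X\rangle_C$.
\end{Thm}

\noindent
The idea behind Theorem~\ref{thm:field} comes from Walsberg \cite{Walsberg}, who shows that a subset of $\mathbb{R}$ of positive coarse dimension has a power with a dense linear image.
He plays two facts against each other.
Projecting a square along a direction which its difference set avoids doubles the dimension, and the dimensions of all linear images are bounded.
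We run this argument with the spaces $V_\ell$ in place of balls, and finish with a discrete form of the automatic continuity argument of Edgar and Miller \cite{EM}.
A similar use of quotients of differences appears in Bourgain, Katz, and Tao \cite{BKT}.

\medskip\noindent
The deduction of Theorem~\ref{thm:main} follows the scheme of Bourgain and Gamburd \cite{BG-p}, including the multiplicity argument of Sarnak and Xue \cite{SX}.
Filling the abelian layers of the congruence filtration by commutators and sums of adjoint operators is a known method, see \cite{BG-pn,BV,HdS,Dinai}.
Section~\ref{sec:escape} is built on a lemma of Furstenberg \cite{Furst}.

\section{Local and global notions}\label{sec:notions}
\noindent
Let $\OO$ be the valuation ring of $K$, $\m$ its maximal ideal, and $q=|\OO/\m|$.
We also write $v$ for the normalized valuation.
Given a matrix $Y$ we let $v(Y)$ be the least valuation of an entry of $Y$.
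The first fact concerns the spaces $V_\ell$.

\begin{Fact}\label{fact:global}
Suppose $\Omega\subseteq\OO$.
\begin{enumerate}
\item There is a $c_1$ such that for all $\ell\geq1$ we have $|V_\ell|\leq e^{c_1\ell}$, and $v(x)\leq c_1\ell$ for all nonzero $x\in V_\ell$.
\item For each $D$, only finitely many subfields of $k$ have index at most $D$.
\end{enumerate}
\end{Fact}

\noindent
For (1), note that $V_\ell$ lies in the Riemann--Roch space of $\ell$ times a fixed divisor.
For (2), such a subfield has bounded genus and a place of bounded degree.
By Riemann--Roch it is generated by elements of bounded height, and $k$ has finitely many of these.

\medskip\noindent
From now on $\Gamma$ and $G$ are as in Theorem~\ref{thm:main}, $d=\dim\G$, and $E=\End_k(\g)$.
Each finite index subgroup $\Gamma'$ of $\Gamma$ has open closure and is therefore Zariski dense.
By Burnside's theorem $\Ad\Gamma'$ spans $E$ over $k$.
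As $G$ is compact we may embed $\G$ in some $\GL_n$, over $k$, so that $G\subseteq\GL_n(\OO)$.
The \textbf{depth} of $g\in G$ is $v(g-1)$.
We put
$$ G_a=\{g\in G: v(g-1)\geq a\}\qquad\text{and}\qquad \g_a=\{Y\in\g\otimes K: v(Y)\geq a\}=\m^a\g_0. $$
Fix a $k$-basis of $\g$ which is an $\OO$-basis of $\g_0$, and use it to identify $E$ with $M_d(k)$.

\begin{Fact}\label{fact:local}
There is a $c_0\in\N$ with the following properties.
\begin{enumerate}
\item If $a>c_0$ then for every $g\in G_a$ there is a $Y\in\g_a$ with $v(g-1-Y)\geq 2a-c_0$, and every $Y\in\g_a$ arises in this way.
For $a\leq b\leq 2a-c_0$ this gives a $G$-equivariant isomorphism $G_a/G_b\to\g_a/\g_b$.
\item The additive span of $[\g_0,\g_0]$ contains $\g_{c_0}$.
\item For every $Y\in\g\otimes K$ there is a $Y'\in\g_0$ with $v([Y,Y'])\leq v(Y)+c_0$.
\end{enumerate}
\end{Fact}

\noindent
Item (1) is the implicit function theorem: near $1$ the group $G$ is the graph over its tangent space of an analytic map vanishing to second order.
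Items (2) and (3) hold because $\g$, being nonabelian and irreducible under $\Ad$, is perfect and has trivial center.
By (1) we have $|G/G_N|=q^{dN+O(1)}$.
If $g$ has depth $a>c_0$ we let $Y_g$ be an element $Y$ as in (1), so $v(Y_g)=a$.

\begin{Lem}\label{lem:quasi}
There is a $\kappa>0$ such that the following holds for all large $N$.
Every irreducible representation $\rho$ of $G/G_N$ which is nontrivial on $G_{N-1}$ has dimension at least $|G/G_N|^\kappa$.
\end{Lem}

\begin{proof}
Let $a=\lceil 2N/3\rceil$ and identify $G_a/G_N$ with $\g_a/\g_N$.
Some character $\chi$ of this group occurs in $\rho$ and is nontrivial on $\g_{N-1}$.
All $G$-conjugates of $\chi$ occur as well, so it is enough to bound the orbit of $\chi$ from below.
For $i\leq N-a$ let $\chi_i$ be the restriction of $\chi$ to $\g_{N-i}$.
Note that $G_i$ fixes $\chi_i$.

Let $s=c_0+1$ and suppose $2s\leq i\leq N-a-s$.
By Fact~\ref{fact:local}(2) there are $Y\in\g_i$ and $Y'\in\g_{N-i-s}$ with $\chi([Y,Y'])\neq1$.
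Take $g\in G_i$ with $v(g-1-Y)\geq 2i-c_0$.
Then $gY'g^{-1}-Y'\equiv[Y,Y']$ modulo $\g_N$, so $g$ moves $\chi_{i+s}$.
Hence the stabilizer of $\chi_{i+s}$ is a proper subgroup of the stabilizer of $\chi_i$.
It follows that the orbit of $\chi$ has at least $2^{N/3s-O(1)}$ elements.
\end{proof}

\section{Proof of Theorem~\ref{thm:field}}
\noindent
The place $v$ does not appear in Theorem~\ref{thm:field}, so in this section we may suppose $\Omega\subseteq\OO$.
Everything turns on the following dichotomy.
If $X$ is a finite subset of a field $F$ and $\xi_1,\ldots,\xi_r$ lie in an extension of $F$, then either the $\xi_i$ are linearly dependent over $F$ or
\begin{equation}\label{eq:direct}
|\xi_1X+\cdots+\xi_rX|=|X|^r.
\end{equation}
We first pass to larger scales without losing too much dimension.

\begin{Lem}\label{lem:scale}
For every $\alpha>0$ there is a $j$ such that the following holds for large $\ell$.
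If $X\subseteq V_\ell$, $|X|\geq e^{\alpha\ell}$, and $T\geq1$, then there is an $X_T\subseteq V_{jT\ell}\cap\langle X\rangle_{C}$ with $|X_T|=|X|^T$, where $C$ depends only on $\alpha$ and $T$.
\end{Lem}

\begin{proof}
By the pigeonhole principle there is a nonzero $x\in X-X$ with $v(x)\geq\alpha\ell/(2\log q)$.
Choose $j\geq 1$, depending only on $\alpha$, so that $z=x^j$ satisfies $v(z)>c_1\ell$.
Let $X_T=X+zX+\cdots+z^{T-1}X$.
Nonzero elements of $X-X$ have valuation between $0$ and $c_1\ell$.
So in a sum $\sum z^i(x_i-x_i')$ the first nonzero term has smaller valuation than all later terms.
Hence $|X_T|=|X|^T$.
\end{proof}

\noindent We are ready to prove Theorem~\ref{thm:field}.

\begin{proof}
We first bound the index.
Fix an integer $r>2c_1/\alpha$ and suppose $[k:k_0]\geq r$.
The $k_0$-spans of $V_0,V_1,\ldots$ increase strictly until they reach $k$, so $V_r$ contains $r$ elements which are linearly independent over $k_0$.
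By \eqref{eq:direct} we get $e^{\alpha r\ell}\leq|V_{\ell+r}|\leq e^{c_1(\ell+r)}$, which fails for $\ell\geq r$.

Suppose that the second claim fails for some $\alpha$ and $L$.
Then there are $\ell_i\to\infty$, sets $X^{(i)}\subseteq V_{\ell_i}$ of size at least $e^{\alpha\ell_i}$, and $x_i,y_i\in V_{L\ell_i}$ such that $u_i=x_i/y_i$ lies in $\F_p(X^{(i)})$ but is not a quotient of elements of $\langle X^{(i)}\rangle_i$.
Let ${}^*k$ be an ultrapower of $k$ by a nonprincipal ultrafilter on $\N$.
We write $X,x,y,u$ for the ultraproducts of $X^{(i)},x_i,y_i,u_i$, and $V_{j\ell}$ for that of the $V_{j\ell_i}$.
Let $\mathcal{K}$ be the fraction field of the ring $\bigcup_{j\in\N}V_{j\ell}$.
Let $Q_C$ be the internal set of quotients of elements of $\langle X\rangle_C$, and let $\mathcal{F}=\bigcup_{C\in\N}Q_C$.
Then $\mathcal{F}$ is a subfield of $\mathcal{K}$ and $u\in\mathcal{K}\setminus\mathcal{F}$.

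We show that $[\mathcal{K}:\mathcal{F}]$ is finite.
Suppose $\xi_1,\ldots,\xi_r\in\mathcal{K}$ are linearly independent over $\mathcal{F}$.
After clearing denominators they lie in $V_{j'\ell}$ for some $j'\in\N$.
For $T\in\N$, Lemma~\ref{lem:scale} gives an internal $X_T\subseteq\mathcal{F}\cap V_{jT\ell}$ of size $|X|^T$.
The map $(w_1,\ldots,w_r)\mapsto\sum\xi_hw_h$ injects $X_T^r$ into $V_{(jT+j')\ell}$.
Comparing sizes gives $\alpha Tr\leq c_1(jT+j')$.
Letting $T\to\infty$ we get $r\leq c_1j/\alpha$.Fix a basis of $\mathcal{K}$ over $\mathcal{F}$ and let $\Phi:\mathcal{K}\to M_r(\mathcal{F})$ be the regular representation.
Fix an integer $j\geq\max(L,1)$.
For each $C$, the set of $w\in V_{j\ell}$ such that $\Phi(w)$ has entries in $Q_C$ is internal, and so is the restriction of $\Phi$ to this set.
These sets increase and cover $V_{j\ell}$.
By countable saturation one of them equals $V_{j\ell}$.
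Thus $\Phi$ is internal on $V_{j\ell}$.

The ring $R=\F_p[\Omega]$ is finitely presented as a commutative $\F_p$-algebra, and the matrices $\Phi(z)$, $z\in\Omega$, commute and satisfy its defining relations.
By \L o\'s's theorem they define homomorphisms $\Psi_i:R\to M_r(k)$ for almost all $i$.
Let $\Psi$ be the ultraproduct of the $\Psi_i$.
The set of $w\in V_{j\ell}$ with $\Phi(w)=\Psi(w)$ is internal, contains $1$, and is closed under addition.
If it contains $w\in V_{j\ell-1}$ then it contains $zw$ for all $z\in\Omega$.
By internal induction it is all of $V_{j\ell}$.

As $X\subseteq\mathcal{F}$ we have $\Psi(w)=\Phi(w)=wI$ for all $w\in X$.
So for almost all $i$ we have $\Psi_i(w)=wI$ for every $w$ in the ring $\F_p[X^{(i)}]$.
Write $u_i=w/w'$ with $w,w'$ in this ring.
Applying $\Psi_i$ to $w'x_i=wy_i$ gives $\Psi_i(x_i)=u_i\Psi_i(y_i)$.
Hence $\Phi(x)=u\Phi(y)$, and so $\Phi(u)=uI$.
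But the entries of $\Phi(u)$ lie in $\mathcal{F}$ and $u$ does not, a contradiction.
\end{proof}

\section{Escape from subgroups}\label{sec:escape}
\noindent
Theorem~\ref{thm:field} leaves only finitely many subfields to consider.
The next lemma deals with one subfield at a time.

\begin{Lem}\label{lem:escape}
For every finite index subfield $k_0$ of $k$ there is a $c>0$ with the following property.
Let $\Lambda$ be a subgroup of $\Gamma$ and $W$ the $k_0$-span of $\Ad\Lambda$ in $E$.
If $W$ does not contain $\Ad\Gamma'$ for any finite index subgroup $\Gamma'$ of $\Gamma$, then $\mu^{*\ell}(g\Lambda)\leq e^{-c\ell}$ for all $g\in\Gamma$ and all $\ell$.
\end{Lem}

\begin{proof}
Regard $E$ as a $k_0$-vector space on which $\Gamma$ acts by left multiplication through $\Ad$.
Let $\mathbf{H}$ be the Zariski closure of the image of $\Gamma$, and let $\Gamma_0$ be the preimage in $\Gamma$ of the identity component $\mathbf{H}^\circ$.
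The module $E\otimes_{k_0}\bar k$ has a filtration whose quotients are the twists of $E$ by embeddings $k\to\bar k$.
On each quotient $\mathbf{H}^\circ$ acts through a simple group.
So $\mathbf{H}^\circ$ is an extension of a semisimple group by a unipotent group, and has no nontrivial characters.

We may fix $j=\dim_{k_0}W$, since it takes finitely many values.
Let $U=\bigwedge^j_{k_0}E$ and let $\omega\in U$ span the line corresponding to $W$.
This line is fixed by $\Lambda$.
Its $\Gamma$-orbit is infinite, by our assumption and because $I\in W$.

For a place $w$ of $k_0$ let $U_w$ be the completion of $U$ at $w$.
Let $U_w^b$ be the largest $\Gamma_0$-submodule of $U_w$ such that $\Gamma_0$ has bounded image on each of its composition factors.
It is $\Gamma$-invariant, and it equals $U_w$ for all but finitely many $w$.
Suppose $\omega\in U_w^b$ for every $w$.
Then the eigenvalues of $\Gamma_0$ on the $k_0$-span of $\Gamma_0\omega$ are integral at all places, so they are roots of unity.
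In characteristic $p$ this means that $\Gamma_0$ acts on this span as a torsion group.
A finitely generated torsion linear group is finite, so $\omega$ has a finite orbit, a contradiction.
Hence $\Lambda$ fixes a point of one of the finitely many nonempty projective spaces $\mathbb{P}_w=\mathbb{P}(U_w/U_w^b)$.

We claim that no Borel probability measure $\nu$ on $\mathbb{P}_w$ is $\Gamma$-invariant.
Otherwise take a subspace $U_1$ of least dimension with $\nu(\mathbb{P}(U_1))>0$.
Its distinct translates have equal measure and null intersections, so there are finitely many of them.
Thus $U_1$ is invariant under $\mathbf{H}^\circ$, and $\Gamma_0$ preserves the restriction of $\nu$ to $\mathbb{P}(U_1)$.
This restriction vanishes on proper subspaces.
Now $\Gamma_0$ has bounded image in $\mathrm{PGL}(U_1)$, as otherwise a rescaled sequence in $\Gamma_0$ converges to a nonzero singular map, whose image then carries the restriction.
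As $\Gamma_0$ acts on $U_1$ with determinant one, it has bounded image in $\GL(U_1)$.
This contradicts the maximality of $U_w^b$ and proves the claim.

Let $\tau$ be the representation of $\Gamma$ on $\ell^2(\mathbb{P}_w)$, taken with counting measure.
If $\|\tau(\mu)\|=1$ then, as $1\in S$, there is a sequence of almost invariant unit vectors $\phi_i$.
As $\mathbb{P}_w$ is compact, the probability measures $|\phi_i|^2$ then accumulate at an invariant probability measure.
So $\|\tau(\mu)\|\leq e^{-c}$ for some $c>0$ and each of the finitely many $w$.
If $\Lambda$ fixes $x\in\mathbb{P}_w$ then
$\mu^{*\ell}(g\Lambda)\leq\langle\tau(\mu)^\ell\delta_x,\delta_{gx}\rangle\leq e^{-c\ell}$.
\end{proof}

\section{Growth}
\noindent
Choose $\Omega\subseteq k\cap\OO$ so that it generates $k$ and contains the entries of all elements of $S$ and of $\Ad S$.
Implied constants may depend on $\Gamma$, $S$, and the choices made so far.
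Any further dependence is shown by a subscript, and $\ell$ is always sufficiently large.

\medskip\noindent
Let $c$ be given by Lemma~\ref{lem:escape} for $k_0=k$.
Let $0<\varepsilon\leq c/2$ be a constant, which will be fixed in the proof of Lemma~\ref{lem:scalars}.
We call $B\subseteq S^\ell$ \textbf{large} if $B$ is symmetric, $1\in B$, and $\mu^{*\ell}(B)\geq e^{-\varepsilon\ell}$.
Then $\mu^{*j\ell}(B^j)\geq e^{-\varepsilon j\ell}$.
Applying Lemma~\ref{lem:escape} to the kernel of $\Ad$ we get
\begin{equation}\label{eq:kesten}
|B^j|\geq|\Ad(B^j)|\geq e^{cj\ell/2}\quad\text{for all}\quad j\geq1.
\end{equation}
Let $\mathcal{E}_C$ be the set of sums of at most $C$ elements of $\pm\Ad(B^C)$.
We find scalars in $\mathcal{E}_C$ by using central polynomials, which go back to Formanek and Razmyslov, see \cite[Chapter 1]{Rowen}.

\begin{Fact}\label{fact:central}
There is a multilinear noncommutative polynomial with integer coefficients which takes only scalar values on $M_d(k)$ and does not vanish identically on $M_d(k)$.
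\end{Fact}

\begin{Lem}\label{lem:scalars}
Suppose $B$ is large, and let $\alpha=c/(2d^4)$.
Then $\Ad(B^{d^2})$ contains a $k$-basis $e_1,\ldots,e_{d^2}$ of $E$.
Moreover there is an $X\subseteq V_{O(\ell)}$ such that $|X|\geq e^{\alpha\ell}$, $X\cdot I\subseteq\mathcal{E}_{O(1)}$, and $\F_p(X)$ is dense in $K$ and has index $O(1)$ in $k$.
\end{Lem}

\begin{proof}
Let $\Lambda$ be the group generated by $B$, so $\mu^{*\ell}(\Lambda)\geq e^{-\varepsilon\ell}$.
By Lemma~\ref{lem:escape}, $\Ad\Lambda$ spans $E$ over $k$.
The spans of the sets $\Ad(B^j)$ increase strictly until they reach $E$, and this gives the basis.

Substitute suitable basis elements for all but one of the variables of the polynomial in Fact~\ref{fact:central}.
We obtain a map $y\mapsto\lambda(y)I$, where $\lambda$ is a nonzero linear functional on $E$.
Let
$$ X=\{\lambda(e_iye_j): y\in\Ad(B^{2d^2}),\ 1\leq i,j\leq d^2\}. $$
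Then $X\cdot I\subseteq\mathcal{E}_{O(1)}$, and hence $X\subseteq V_{O(\ell)}$.
As $E$ is a simple algebra, the $d^4$ functionals $y\mapsto\lambda(e_iye_j)$ separate the points of $E$.
So $|X|^{d^4}\geq|\Ad B|$, and \eqref{eq:kesten} gives $|X|\geq e^{\alpha\ell}$.

By Theorem~\ref{thm:field}, the index of $k_0=\F_p(X)$ is bounded independently of $\varepsilon$.
By Fact~\ref{fact:global}(2) there are finitely many possible $k_0$.
We fix $\varepsilon$ to be smaller than the constant of Lemma~\ref{lem:escape} for each of them.

The coordinates $y_h$ of an element $y=\sum y_he_h$ of $\Ad(B^{2d^2})$ form the unique solution of the linear system $\sum_h y_h\lambda(e_ie_he_j)=\lambda(e_iye_j)$.
This system is defined over $k_0$, so $y_h\in k_0$.
Thus $W=\bigoplus k_0e_h$ is a ring containing $\Ad B$, and is the $k_0$-span of $\Ad\Lambda$.
By Lemma~\ref{lem:escape} it contains $\Ad\Gamma'$ for some $\Gamma'$ of finite index.

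Let $K_0$ be the closure of $k_0$ in $K$.
The closure $\overline{W}=\bigoplus K_0e_h$ of $W$ contains $\Ad G_a$ for large $a$.
Take $\theta\in K_0$ nonzero with $v(\theta)>0$, and any $Y\in\g\otimes K$.
For large $j$, Fact~\ref{fact:local}(1) gives $g_j\in G$ with $v(g_j-1-\theta^jY)\geq 2jv(\theta)-O_Y(1)$.
Then $\theta^{-j}(\Ad g_j-I)$ tends to $\operatorname{ad}Y$.
So $\overline{W}$ contains the nonzero $K$-subspace $\operatorname{ad}(\g\otimes K)$.
Looking at one coordinate we see that $K_0=K$.
\end{proof}

\noindent
For the rest of this section $B$ is large and $e_i$ and $X$ are as in Lemma~\ref{lem:scalars}.
Let $\gamma$ be the valuation of the determinant of the $d^2\times d^2$ matrix formed by the $e_i$.
Then $\gamma=O(\ell)$ by Fact~\ref{fact:global}(1), and $\sum\OO e_i$ contains $\m^\gamma\End(\g_0)$.
Hence
\begin{equation}\label{eq:lattice}
\g_{v(Y)+\gamma}\subseteq\sum_i\OO\, e_iY\subseteq\g_{v(Y)}\quad\text{for all nonzero}\quad Y\in\g\otimes K.
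\end{equation}

\begin{Lem}\label{lem:window}
Let $M\geq1$ be an integer and $m=M\ell$.
There are $0\leq\beta=O_M(\ell)$ and $Z\subseteq\m^\beta$ such that $Z\cdot I\subseteq\mathcal{E}_{O_M(1)}$ and $Z$ meets at least $q^{m-O(\ell)}$ cosets of $\m^{\beta+m}$.
\end{Lem}

\noindent
It is important that the last implied constant does not depend on $M$.

\begin{proof}
The field $k_0=\F_p(X)$ is dense in $K$, so it contains a uniformizer and a set of representatives of $\OO/\m$.
Fix these for each of the finitely many possible $k_0$.
Truncated power series then give a set $\Xi\subseteq k_0$ of representatives of $\OO/\m^m$, each of which is a quotient of two elements of $V_{O(m)}$.

Choose $r=O_M(1)$ with $|X|^r\geq q^m$, and choose $\xi_1,\ldots,\xi_r\in\Xi$ independently and uniformly at random.
Nonzero elements of $X-X$ have valuation $O(\ell)$.
So if $x,x'\in X^r$ are distinct then $\sum\xi_ix_i\equiv\sum\xi_ix_i'$ modulo $\m^m$ with probability at most $q^{-m+O(\ell)}$.
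Fix a choice of the $\xi_i$ for which this congruence has at most $|X|^r+|X|^{2r}q^{-m+O(\ell)}$ solutions $(x,x')$.
By Cauchy--Schwarz, $\xi_1X+\cdots+\xi_rX$ meets at least $q^{m-O(\ell)}$ cosets of $\m^m$.

By Theorem~\ref{thm:field} each $\xi_i$ is a quotient of elements of $\langle X\rangle_{O_M(1)}$.
Let $b$ be the product of the $r$ denominators, $\beta=v(b)$, and $Z=b(\xi_1X+\cdots+\xi_rX)$.
Then $Z\subseteq\langle X\rangle_{O_M(1)}$, and $\beta=O_M(\ell)$ by Fact~\ref{fact:global}(1).
\end{proof}

\begin{Lem}\label{lem:depth}
There are $g_j\in B^{O_j(1)}$, $j\geq0$, whose depths $a_j$ satisfy $\ell\leq a_0=O(\ell)$ and $\ell\leq a_{j+1}-a_j=O(\ell)$.
\end{Lem}

\begin{proof}
By \eqref{eq:kesten} there is an $i=O(1)$ such that $|B^i|>|G/G_{\gamma+2c_0+\ell}|$.
So there is an $h\neq1$ in $B^{2i}$ of depth $a_0\geq\gamma+2c_0+\ell$.
Fact~\ref{fact:global}(1) shows that $a_0=O(\ell)$.
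Put $g_0=h$.

Suppose $g=g_j$ is given and has depth $a\geq a_0$.
By Fact~\ref{fact:local}(3) and \eqref{eq:lattice} there is a basis element $e=\Ad x$, with $x\in B^{d^2}$, such that
$$ a+a_0\leq v([Y_g,eY_h])\leq a+a_0+\gamma+c_0. $$
Let $h'=xhx^{-1}$ and $g_{j+1}=gh'g^{-1}h'^{-1}$.
The depth of $g_{j+1}$ is the valuation of $gh'-h'g=[g-1,h'-1]$.
This matrix differs from $[Y_g,eY_h]$ by a matrix of valuation at least $a+2a_0-c_0$, which exceeds $a+a_0+\gamma+c_0$.
So $a_{j+1}=v([Y_g,eY_h])$.
\end{proof}

\begin{Thm}\label{thm:growth}
For every $\eta>0$ there are $L$ and $C$ such that the following holds for all sufficiently large $\ell$.
If $B\subseteq S^\ell$ is large and $L\ell\leq N\leq2L\ell$, then the image of $B^C$ in $G/G_N$ has at least $|G/G_N|^{1-\eta}$ elements.
\end{Thm}

\begin{proof}
Fix $M$ and let $m,\beta,Z$ be as in Lemma~\ref{lem:window}.
Suppose $g\in B^{C'}$ has depth $a\geq\beta+\gamma+m+c_0$.
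We claim that $B^{O_{M,C'}(1)}\cap G_{a+\beta}$ meets at least $q^{d(m-O(\ell))}$ cosets of $G_{a+\beta+\gamma+m}$.

Given $T=\sum\pm\Ad x_i$ in $\mathcal{E}_{C''}$, let $g^T=\prod x_ig^{\pm1}x_i^{-1}$.
This lies in a power of $B$ bounded in terms of $C'$ and $C''$.
The isomorphism $G_a/G_{2a-c_0}\to\g_a/\g_{2a-c_0}$ sends $g^T$ to $TY_g$.
By Nakayama's lemma, and after reindexing, $e_1Y_g,\ldots,e_dY_g$ is an $\OO$-basis of the lattice $\mathcal{L}=\sum_i\OO\,e_iY_g$.
For $z\in Z^d$ the operator $T_z=z_1e_1+\cdots+z_de_d$ lies in $\mathcal{E}_{O_M(1)}$.
The vectors $T_zY_g$ lie in $\g_{a+\beta}$ and meet at least $q^{d(m-O(\ell))}$ cosets of $\m^{\beta+m}\mathcal{L}$.
By \eqref{eq:lattice} this lattice contains $\g_{a+\beta+\gamma+m}$.
As $a+\beta+\gamma+m\leq2a-c_0$, the claim follows.

Among the depths given by Lemma~\ref{lem:depth} choose $a^{(1)}<a^{(2)}<\cdots$ such that
$$ \beta+\gamma+m+c_0\leq a^{(1)}=O_M(\ell)\qquad\text{and}\qquad m+\gamma\leq a^{(i+1)}-a^{(i)}\leq m+O(\ell). $$
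Let $t$ be the number of $i$ with $a^{(i)}+\beta+\gamma+m\leq N$.
Then
$$ \frac{N-O_M(\ell)}{m+O(\ell)}\leq t\leq 2L. $$
For each $i\leq t$ the claim gives a set $A_i\subseteq B^{O_{M,L}(1)}\cap G_{a^{(i)}+\beta}$ of $q^{d(m-O(\ell))}$ elements which are distinct modulo $G_{a^{(i)}+\beta+\gamma+m}$.
This last group contains $A_{i+1},\ldots,A_t$ and $G_N$.
So we can recover $u_1,u_2,\ldots,u_t$ in turn from the image in $G/G_N$ of a product $u_1\cdots u_t$ with $u_i\in A_i$.
Hence the image of $B^{O_{M,L}(1)}$ has at least $q^{td(m-O(\ell))}$ elements, and
$$ td(m-O(\ell))\geq dN\cdot\frac{M-O(1)}{M+O(1)}\left(1-\frac{O_M(1)}{L}\right). $$
Choose first $M$ and then $L$ so that the right side is at least $(1-\eta/2)dN$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\noindent
We need the weighted Balog--Szemer\'edi--Gowers lemma of Bourgain and Gamburd \cite{BG-p}, in the form given in \cite[Lemma 1.4.1]{Tao}.
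Norms on a finite group are taken with respect to counting measure.

\begin{Fact}\label{fact:bsg}
There is an absolute constant $A$ with the following property.
Let $\nu$ be a symmetric probability measure on a finite group, let $J\geq2$, and suppose $\|\nu*\nu\|_2>J^{-1}\|\nu\|_2$.
Then there is a symmetric set $H$ containing $1$ such that $|H|\leq J^A\|\nu\|_2^{-2}$, $|H^j|\leq J^{Aj}|H|$ for all $j\geq1$, and $\nu(xH)\geq J^{-A}$ for some $x$.
\end{Fact}

\noindent We can now prove Theorem~\ref{thm:main}.

\begin{proof}
Let $\kappa$ be as in Lemma~\ref{lem:quasi}, $\eta=\kappa/4$, and $L,C$ as in Theorem~\ref{thm:growth}.
Let $N$ be large, $\bar G=G/G_N$, and $\nu_r$ the image of $\mu^{*r}$ in $\bar G$.
Choose an even $\ell$ with $L\ell\leq N\leq2L\ell$.
Let $J=e^{\delta N}$, where $\delta>0$ is small and independent of $N$.

We claim that if $r\geq\ell$ and $\|\nu_r\|_2^2>|\bar G|^{-1+2\eta}$ then $\|\nu_{2r}\|_2\leq J^{-1}\|\nu_r\|_2$.
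Suppose not, and apply Fact~\ref{fact:bsg} to $\nu_r$ to obtain $H$.
As $\nu_r=\nu_{r-\ell/2}*\nu_{\ell/2}$ there is a $y$ with $\nu_{\ell/2}(yH)\geq J^{-A}$.
By symmetry
$$ \nu_\ell(H^2)\geq\nu_{\ell/2}(Hy^{-1})\,\nu_{\ell/2}(yH)\geq J^{-2A}. $$
Let $B$ be the set of elements of $S^\ell$ whose image lies in $H^2$.
If $4AL\delta\leq\varepsilon$ then $B$ is large, so Theorem~\ref{thm:growth} gives
$$ |\bar G|^{1-\eta}\leq|H^{2C}|\leq J^{(2C+1)A}\,|\bar G|^{1-2\eta}. $$
This is false when $\delta$ is small enough, and the claim is proved.

As $\log|\bar G|=O(N)$, a bounded number of applications of the claim yields an $r=O(N)$ with $\|\nu_r\|_2^2\leq|\bar G|^{-1+2\eta}$.
Let $\rho$ be an irreducible representation of $\bar G$ which is nontrivial on $G_{N-1}$.
As $\rho(\mu)$ is self-adjoint, Lemma~\ref{lem:quasi} and the Plancherel formula give
$$ |\bar G|^{\kappa}\,\|\rho(\mu)\|^{2r}\leq\dim\rho\cdot\|\rho(\nu_r)\|_{\mathrm{HS}}^2\leq|\bar G|\,\|\nu_r\|_2^2\leq|\bar G|^{\kappa/2}. $$
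Hence $\|\rho(\mu)\|\leq|\bar G|^{-\kappa/4r}$, which is bounded away from $1$ independently of $N$.

Every irreducible unitary representation of $G$ factors through some $G/G_N$, so only finitely many nontrivial $\rho$ remain.
Each of them satisfies $\|\rho(\mu)\|<1$, because $1\in S$ and $\Gamma$ is dense in $G$.
\end{proof}

\section{A corollary in $\SL_n$}
\noindent
To deduce Theorem~\ref{thm:sl} we use a special case of the main results of Pink \cite{Pink}.

\begin{Fact}\label{fact:pink}
Suppose $p\nmid n$ and $G$ is a compact Zariski dense subgroup of $\SL_n(K)$.
If the traces of the elements of $\Ad G$ generate a dense subfield of $K$, then $G$ is open.
\end{Fact}

\begin{proof}[Proof of Theorem~\ref{thm:sl}]
Let $k=\F(t)$ and let $v$ be the place given by $P$.
The closure $G$ of $\Gamma$ lies in $\SL_n(\OO)$, so it is compact, and it is open by Fact~\ref{fact:pink}.
As $p\nmid n$, the adjoint representation of $\SL_n$ is absolutely irreducible.
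So $\Gamma$ has a spectral gap in $G$ by Theorem~\ref{thm:main}.
The image of $\Gamma$ in $\SL_n(\F[t]/P^N)$ is $G/G_N$, and adding $1$ to $S$ does not affect expansion.
Finally, expanders have logarithmic diameter and $\log|G/G_N|=O(N)$.
\end{proof}

\end{document}
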